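\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{cor*}{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Down-up algebras and $abc$-polynomials]
{Weyl's theorem for down-up algebras and the irreducibility of the $abc$-polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carvalho and Musson showed that complete reducibility fails for the down-up algebra $A_\eta$ exactly when a power of $\eta$ is a root of a polynomial $(bx^{b+c}-(b+c)x^b+c)/(x-1)^2$ with $b,c$ coprime. We prove that all these polynomials are irreducible over $\Q$. This settles a problem of Borisov, and includes Filaseta's conjecture that $1+2x+\dots+nx^{n-1}$ is irreducible for every $n\geq2$. As a consequence we classify all finite dimensional $A_\eta$-modules, for every $\eta$.
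\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic zero and let $\eta\in K^*$. We write $A_\eta$ for the $K$-algebra generated by $d$ and $u$ subject to
$$d^2u=(1+\eta)dud-\eta ud^2+d,\qquad du^2=(1+\eta)udu-\eta u^2d+u.$$
This is one of the down-up algebras of Benkart and Roby \cite{BR}. The values $\eta=1$ and $\eta=-1$ give $U(sl_2)$ and $U(osp(1,2))$.

Carvalho and Musson \cite[5.4]{CM} showed that the $A_\eta$ are the only Noetherian down-up algebras which can satisfy Weyl's theorem on complete reducibility. For $\eta\neq1$ they proved that it holds if and only if $\eta$ lies in none of the sets
$$X_{m,n}=\{\eta\in K^*\mid \eta^m\neq1\neq\eta^n,\ n(\eta^m-1)=m(\eta^n-1)\},\qquad 1\leq m<n.$$
They credit this form of the criterion to Jordan; see also \cite{J}. They showed that roots of unity are never exceptional. It remained to find out which numbers are exceptional, and what the finite dimensional modules are in that case.

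The difficulty is arithmetic. For coprime positive integers $b,c$ put $a=b+c$ and
$$F_{b,c}(x)=\frac{bx^a-ax^b+c}{(x-1)^2}\in\Z[x].$$
If $t=\gcd(m,n)$, $m=bt$ and $n=at$, then $X_{m,n}$ is the set of roots of $F_{b,c}(x^t)$. The $F_{b,c}$ are the \emph{$abc$-polynomials} of Borisov \cite{Bo}. He expected all of them to be irreducible, and proved this for a set of triples $(a,b,c)$ of density one. The case $c=1$ is older. Here $F_{n,1}$ is the derivative of $1+x+\dots+x^n$, and Filaseta conjectured in 1986 that it is always irreducible. Borisov, Filaseta, Lam and Trifonov \cite{BFLT} proved this for all but $O(T^{1/3+\epsilon})$ of the integers $n\leq T$. To our knowledge both problems have remained open.

\subsection{}\label{A} Our main result settles them.

\begin{thm*}
If $b,c$ are coprime positive integers with $b+c\geq3$, then $F_{b,c}$ is irreducible over $\Q$. In particular $1+2x+\dots+nx^{n-1}$ is irreducible for all $n\geq2$.
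\end{thm*}

\subsection{}\label{B} It follows that Weyl's theorem never fails in more than one block. Part i) below is in \cite{CM}.

\begin{thm*}
The sets $X_{m,n}$ are pairwise disjoint, and $|X_{m,n}|=n-2\gcd(m,n)$. Suppose $\eta\neq1$.
\begin{itemize}
\item[i)] If $\eta$ lies in no $X_{m,n}$, then all finite dimensional $A_\eta$-modules are semisimple. There is one simple module of each dimension $j$ with $\eta^j\neq1$, and there are no others of finite dimension.
\item[ii)] If $\eta\in X_{m,n}$, there is one simple module $L_j$ of each finite dimension $j\neq n$, and none of dimension $n$. Exactly four indecomposable finite dimensional modules are not simple. They are uniserial, with composition series
$$(L_m,L_{n-m}),\quad (L_{n-m},L_m),\quad (L_m,L_{n-m},L_m),\quad (L_{n-m},L_m,L_{n-m}).$$
\end{itemize}
\end{thm*}

In section 2 we describe the $p$-adic roots of $F_{b,c}$. Newton polygons are already used for this purpose in \cite{Bo} and \cite{BFLT}. The information they give is weakest when $abc$ is divisible by high powers of small primes, and those are the cases to be overcome. We do so by measuring the distances between suitable \emph{powers} of the roots of a factor. The comparison of complex and $p$-adic distances is a familiar idea from the theory of heights \cite{M}, \cite{FRL}.

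In section 3 we treat the case $c=1$, taking as exponent the largest prime dividing $ab$. In section 4 we bound a resultant from below, using a polynomial with only two critical values and an inequality of Nehari \cite{N}. In section 5 this gives the remaining cases of Theorem \ref{A}. Theorem \ref{B} is proved in section 6. The one table we quote is the list, in \cite{L}, of consecutive integers with no prime factor above $7$. All other numerical statements can be checked with a pocket calculator.

\subsection{}\label{notation} From now on $b,c$ are coprime, $a=b+c\geq3$, $F=F_{b,c}$ and $f=(x-1)^2F$. The polynomial $F$ has leading coefficient $b$, constant term $c$, and $F(1)=abc/2$. Interchanging $b$ and $c$ inverts its roots. If $x$ is a root of $f$, put
\begin{equation}\label{s}
s=s(x)=\frac{x^a-1}{a}=\frac{x^b-1}{b}=\frac{x^a-x^b}{c},\qquad\text{so that }\ xf'(x)=abcs.
\end{equation}
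Since $s=0$ only for $x=1$, the roots of $F$ are simple. Any one of $x^a,x^b,x^c$ determines the other two, and hence determines $x$. The equation $bx^c+cx^{-b}=a$ shows that no root of $F$ has absolute value $1$.

We consider factorizations $F=gh$ in $\Z[x]$ with $\delta=\deg g\geq1$. We write $b_g$ and $c_g$ for the absolute values of the leading and constant coefficients of $g$. The group of $N$th roots of unity is $\mu_N$. When a prime $p$ is under discussion, roots are taken in $\overline{\Q}_p$ and $v$ is the valuation with $v(p)=1$.

\section{The $p$-adic roots}

\subsection{}\label{large} The Newton polygon of $f$ shows the following. If $p\nmid bc$, all roots are units. If $p^e\|b$ with $e\geq1$, there are $c$ \emph{large} roots, of valuation $-e/c$, and the others are units. If $p^e\|c$, there are $b$ \emph{small} roots, of valuation $e/b$, and the others are units.

Suppose $p^e\|b$ and choose $\xi$ with $\xi^c=a/b$. Then $f(\xi w)/(a\xi^b)$ reduces to $w^b(w^c-1)$. So for each $\zeta\in\mu_c$ there is one large root $x$ with $x/\xi\equiv\zeta$. We call $\zeta$ its \emph{label}.

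\begin{lem*}
\begin{itemize}
\item[i)] If $x,x'$ are large, then $v((x/x')^c-1)\geq eb/c$.
\item[ii)] The labels of the large roots of $g$ form a union of cosets of $\mu_{c/\gcd(e,c)}$.
\item[iii)] The product of $b_g^a$ and the numbers $s(x)$, for $g(x)=0$, is a nonzero integer. Moreover $b_g\geq(b/5)^{\delta/a}$.
\end{itemize}
\end{lem*}
\begin{proof}
Part i) follows from $x^c=(a/b)(1-(c/a)x^{-b})$. The inertia group multiplies $\xi$, and so the labels, by a subgroup of $\mu_c$. The order of this subgroup is divisible by the denominator of $v(\xi)$, and this gives ii).

By \eqref{s}, at any prime, $s$ is integral if $x$ is, and $v(s)=av(x)$ if $x$ is large. The valuations of the large roots of $g$ add up to $-v(b_g)$. This proves the first claim in iii). If a complex root had $|x|^b\geq4$, then $b|x|^c-a\geq c(\log4-1)$, so $c=|x^b(a-bx^c)|\geq4c(\log4-1)>c$. Hence $|s|<5/b$, and the second claim follows.
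\end{proof}

\subsection{}\label{pieces} For the rest of this section $N$ is one of $a,b,c$, and $q=p^e\|N$ with $e\geq1$. The polynomial $f$ has $N$ unit roots, counting $1$ twice. For each $\omega\in\mu_{N/q}$ exactly $q$ of them are congruent to $\omega$. They form the \emph{cluster} at $\omega$.

Distances between units are unchanged by inversion, so in proofs we may assume $N\neq c$. For a unit $w$ and $i\geq1$, the coefficient of $z^i$ in $f(w(1+z))$ is $\gamma_i=bw^a\binom ai-aw^b\binom bi$. Since $v\binom Ni=e-v(i)$ for $i\leq q$, we have in this range
\begin{equation}\label{coef}
v(\gamma_i)=e-v(i)\ \text{ if }p\mid i,\qquad v(\gamma_i)\geq e\ \text{ otherwise.}
\end{equation}

\begin{lem*}
Each cluster is a disjoint union of \emph{pieces} $\Pi_0,\dots,\Pi_{e-1}$, of sizes $n_0=p$ and $n_j=p^j(p-1)$ for $j\geq1$, with the following properties.
\begin{itemize}
\item[i)] The double root $1$ lies in the piece $\Pi_0$ at $\omega=1$. The roots of $F$ in a piece belong all to $g$ or all to $h$.
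\item[ii)] If $x\in\Pi_i$, $x'\in\Pi_j$ and $i<j$, then $v(x-x')=1/n_j$.
\item[iii)] If $p$ is odd, the $N/p$ \emph{discs} $v(x-\zeta)\geq1/p$, for $\zeta\in\mu_N$, contain $p$ roots of $f$ each, and the roots in a disc lie in one piece.
\end{itemize}
\end{lem*}
\begin{proof}
If $\omega\neq1$ then $v(f(\omega))=e$. By \eqref{coef} the Newton polygon of $f(\omega(1+z))$ passes through $(0,e),(p,e-1),\dots,(p^e,0)$. So there is a set $\Pi_j$ of $n_j$ roots with $v(z)=1/n_j$. If $\omega=1$ the first nonzero coefficient is $\gamma_2=abc/2$. The only change is that $\Pi_0$ consists of the double root and $p-2$ roots with $v(z)=1/(p-2)$. The denominators show that inertia is transitive on the roots of $F$ in each piece. This gives i) and ii), except when two slopes coincide.

That happens only for $\Pi_0,\Pi_1$ with $p=2$, $\omega\neq1$. For these four roots, $z^2/2$ reduces to a root of a quadratic with nonzero linear term. Its two distinct roots divide the four into two pairs, which we take as $\Pi_0,\Pi_1$. Inertia preserves each pair and fixes none of its members, and i), ii) follow.

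For $\zeta\in\mu_N$ we have $v(f(\zeta))\geq e$, so by \eqref{coef} the disc at $\zeta$ contains exactly $p$ roots. If the disc contains $\omega$, they form $\Pi_0$. Otherwise $v(x-\omega)$ is constant on the disc.
\end{proof}

\begin{cor*}
The number of unit roots of $g$ is congruent to $0$ or $-2$ modulo $p$. If $a$ is a power of $p$ and $\delta\leq(a-2)/2$, then $\delta\leq a/p-2$.
\end{cor*}
\begin{proof}
The first claim is immediate. In the second there is one cluster, and $g$ cannot contain $\Pi_{e-1}$.
\end{proof}

\subsection{}\label{loss} For a set $Y$ of roots put $W_k(Y)=\sum v(x^k-x'^k)$, summed over ordered pairs of distinct elements of $Y$. Let $U$ be the set of unit roots of $g$. Put
$$\ell_p=\sum v(x-x'),\qquad \lambda_p=\frac{p\log p}{p^2-1},$$
where $x$ runs over $U$ and $x'$ over the unit roots of $h$.

\begin{lem*}
\begin{itemize}
\item[i)] $\sum_{x\in U}v(s)=v(g(1))$ and $W_1(U)=e|U|-v(g(1))-\ell_p$.
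\item[ii)] $\ell_p\log p\leq N\lambda_p$, and $\ell_p=0$ if $e=1$.
\item[iii)] If $\delta\leq\Delta\leq a$, then $\ell_p\log p\leq\Delta\left(\log\frac a\Delta+\frac{2\log p}{p-1}\right)$.
\end{itemize}
\end{lem*}
\begin{proof}
i) Let $x\in U$. One of $a,b$ is prime to $N$, so $v(s)=v(x-1)$ by \eqref{s}, and $v(f'(x))=e+v(x-1)$. By Gauss's lemma $\sum_Uv(x-1)=v(g(1))$, and $v(f'(x))$ is the sum of $v(x-x')$ over the other unit roots $x'$ of $f$. Summing over $U$ gives $e|U|+v(g(1))=W_1(U)+\ell_p+2v(g(1))$.

ii) In one cluster, call $i<j$ opposite if one of $\Pi_i,\Pi_j$ belongs to $g$ and the other to $h$. Such a pair contributes at most $n_i$. With $n_{-1}=0$, the total is at most
$$\sum_t(n_t-n_{t-1})\cdot\#\{\text{opposite pairs with }t\leq i<j\}.$$
The $n_t$ are nondecreasing, and every count is largest when the pieces alternate between $g$ and $h$. In that case the sum is $p^{e-1}+p^{e-3}+\cdots$, with positive exponents only. This is less than $qp/(p^2-1)$, and there are $N/q$ clusters.

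iii) A root of $g$ in $\Pi_j$ contributes at most $(e-1-j)+1/(p-1)$. At most $a/p^t$ roots have $e-1-j\geq t$. Hence $\ell_p\leq\Delta/(p-1)+\sum_{t\geq1}\min(\Delta,a/p^t)$. Write $a/\Delta=p^iy$ with $1\leq y<p$. The last sum is $\Delta(i+y/(p-1))$, and $(y-1)/(p-1)\leq\log_py$ by concavity.
\end{proof}

\subsection{}\label{powers} Raising to a power that divides $N$ brings the unit roots closer together.

\begin{lem*}
Let $N=km$ and let $Y$ be a set of distinct unit roots of $f$.
\begin{itemize}
\item[i)] If $p\nmid k$, then $W_k(Y)\geq e|Y|^2/m-|Y|/p$.
\item[ii)] If $p\mid k$, then $W_k(U)\geq e|U|^2/m-v(g(1))-\ell_p-\theta$, where $\theta=|U|/(p-1)$ if $p\mid m$ and $\theta=0$ otherwise.
\item[iii)] Let $k=p$ be odd, and let $\Sigma$ be the number of pairs in $Y\times Y$ lying in a common disc. Then
$$W_p(Y)\geq\frac{e|Y|^2}m+\frac{p-2}{p-1}\Big(\Sigma-\frac{|Y|^2}m\Big)-|Y|+\frac{\Sigma-|Y|}p.$$
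\end{itemize}
\end{lem*}
\begin{proof}
Put $r=\max(v(k),1/p)$, $y=x^k$ and $y'=x'^k$. Direct summation gives
\begin{equation}\label{row}
\sum_{\xi\in\mu_m}\min(v(1-\xi),r)=e.
\end{equation}
By \eqref{s}, $(x^N-1)/N$ is given on the roots of $f$ by a Laurent polynomial in $x$ with $p$-integral coefficients. So for unit roots
\begin{equation}\label{lip}
v(y^m-1)\geq e,\qquad v(y^m-y'^m)\geq e+v(x-x').
\end{equation}
It follows that $v(y-\xi)\geq r$ for some $\xi\in\mu_m$, since otherwise $v(y^m-1)$ would be less than the sum \eqref{row}.

For $0\leq t<r$ let $n(t)$ be the order of the subgroup $\{\xi\in\mu_m\mid v(1-\xi)>t\}$. By Cauchy--Schwarz, at least $|Y|^2n(t)/m$ pairs in $Y\times Y$ satisfy $v(y-y')>t$. Integrating over $t$, using \eqref{row}, and removing the diagonal, we get
\begin{equation}\label{trunc}
\sum_{x\neq x'}\min(v(y-y'),r)\geq e|Y|^2/m-r|Y|.
\end{equation}
This proves i).

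Now let $p\mid k$, so $r\geq1$, and suppose $x\neq x'$ and $v(x-x')>0$. By \eqref{row} we have $\sum_\xi\min(v(y-\xi y'),r)=e$, and at most one $\xi$ has $v(y-\xi y')>r$. So \eqref{lip} gives a $\xi$ with $v(y-\xi y')\geq r+v(x-x')$. If $\xi\neq1$ we call the pair exceptional. In that case $0<v(y-y')=v(1-\xi)\leq1/(p-1)$, so $p\mid m$. Also $v(x-x')\leq\epsilon=1/(p^r(p-1))$, by repeated use of $v(w^p-1)\geq\min(pv(w-1),1+v(w-1))$.

For fixed $x$, apply \eqref{coef} with $w=x$ and $i=p^r$. Summing over all unit roots $x'$ of $f$,
$$\sum_{x'}\min(v(x-x'),\epsilon)=\min_i(v(\gamma_i)+i\epsilon)\leq e-r+\frac1{p-1}.$$
This bounds the total of $v(x-x')$ over the exceptional partners of $x$. Every other pair adds at least $v(x-x')$ to \eqref{trunc}. Part ii) now follows from Lemma \ref{loss} i).

In iii) we have $r=1$. Distinct roots in a common disc have $v(y-y')\geq1$, so they are not exceptional, and therefore $v(y-y')\geq1+1/p$. For $1/(p-1)\leq t<1$ we have $n(t)=1$, and the count $|Y|^2/m$ may be replaced by $\Sigma$. These two improvements to \eqref{trunc} give iii).
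\end{proof}

\section{Filaseta's conjecture}

\subsection{}\label{setup} In this section $b=1$, $c=n$ and $a=n+1$. Assume that $F=gh$ with $g$ monic and $1\leq\delta\leq(n-1)/2$. Put $\Delta=\delta+1$ and $M=\log(2n+1)$.

A complex root of $F$ satisfies $1+x+\dots+x^n=n+1$. Hence $|x|>1$, and then $|x|^n\leq2n+1$. Thus
\begin{equation}\label{cg}
\log2\leq\log c_g\leq\delta M/n,
\end{equation}
and similarly $c_h\geq2$. If $p^e\|n$ there is just one small root, so $v(c_g)$ is $0$ or $e$. In particular $n$ is not a prime power.

Let $S$ be the set of roots of $(x-1)g$. If $k$ divides $n$ or $a$, the product $V_k=\prod|x^k-x'^k|$ over ordered pairs of distinct elements of $S$ is a positive integer. Hadamard's inequality for the Vandermonde determinant gives
\begin{equation}\label{had}
\log V_k\leq\Delta\log\Delta+k\delta\Delta M/n.
\end{equation}
If $p^e\|an$, then Lemma \ref{loss} i) gives
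\begin{equation}\label{V1}
v(V_k)\geq v(V_1)=W_1(U)+2v(g(1))\geq e\delta-v(c_g)-\ell_p.
\end{equation}
Taking $k=1$ and using \eqref{cg}, we obtain
\begin{equation}\label{Psi}
\Psi(\delta):=\delta\log(an)-\Delta\log\Delta-\delta(\delta+2)M/n\leq\sum_{p\mid an}\ell_p\log p.
\end{equation}
Let $P$ be the largest prime dividing $an$.

\subsection{}\label{bigP} {\bf Proof of Theorem \ref{A} for $b=1$ and $P\geq11$.}

Let $\delta'$ be the number of roots of $g$ which are $P$-adic units. If $P\nmid c_g$, then $\delta'=\delta\geq P-2$ by Corollary \ref{pieces}. If $P\mid c_g$, then $\delta'=\delta-1$, and \eqref{cg} gives $n\geq61$ and $\delta\geq30$. In both cases $\delta'\geq P-2$. As $P\mid an$ and $n>2\delta$, we have
$$n\geq21,\qquad\Delta\geq10,\qquad\delta'/\Delta\geq0.9,\qquad(\log n)/\Delta\leq1/2.$$
The last inequality follows from $\Delta\geq10$ if $n\leq148$, and from \eqref{cg} otherwise.

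Put $\rho=\Delta/a\leq1/2$, $\Lambda=\log(1/\rho)$ and
$$\kappa_p=\min\Big(\frac{\lambda_p}\rho,\ \Lambda+\frac{2\log p}{p-1}\Big).$$
By Lemma \ref{loss}, $\kappa_p\geq(\ell_p\log p)/\Delta$. Also $\kappa_p\geq(\log p)/p$. Let $\pi\leq(P+5)/3$ be the number of primes up to $P$. Since $\sum_{p\leq7}2\log p/(p-1)<4$, we have
$$\sum_{p<P}\kappa_p\leq(\pi-1)(\Lambda+1),\qquad\sum_{p\leq P}\kappa_p\leq\pi(\Lambda+1).$$

We first bound $\Lambda$. We have $\Psi(\delta)/\Delta\geq(1-\Delta/n)M+\Lambda-1.73$, and $M>(n\log2)/\Delta$ by \eqref{cg}. So \eqref{Psi} gives
$$0.66/\rho+\Lambda-2.5\leq\pi(\Lambda+1).$$
Now $0.66P^{3/2}>\frac{P+2}2\log P+\frac{P+5}3+2.5$ for $P\geq11$. The displayed inequality therefore fails at $\Lambda=\frac32\log P$, and beyond this point its left side grows faster than its right side. Hence
\begin{equation}\label{Lam}
\Lambda<\tfrac32\log P.
\end{equation}

Next we estimate $V_P$. Write $\{n,a\}=\{N,N'\}$ with $P\mid N$, and put $m=N/P$. Let $\Delta_p$ be the number of $p$-adic units in $S$. It is $\Delta-1$ if $p\mid c_g$ and $\Delta$ otherwise. For $p\mid N'$ we use \eqref{V1}. For $p^e\|N$ with $p\neq P$, Lemma \ref{powers} i) gives $v(V_P)\geq e\Delta_p^2/m-\Delta/p$.

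At $P$, by Lemma \ref{pieces}, the disc containing $1$ meets $S$ in $1$ or $P-1$ points, and every other disc meets it in $0$ or $P$ points. So $\Sigma=P\delta'+1$ in Lemma \ref{powers} iii), and
$$v(V_P)\geq\frac{e\Delta_P^2}m+(P-1.2)\delta'-(P-1)\frac{\Delta^2}n-0.1.$$

The terms $e\Delta_p^2/m$ nearly cancel the last term of \eqref{had}. Precisely,
$$\frac{P\delta\Delta M}n-\sum_{p^e\|N}\frac{e\Delta_p^2}m\log p\ \leq\ \frac{P\Delta^2}n\log\Big(2+\frac1n\Big).$$
For $N=a$ this follows from $\Delta/a\geq\delta/n$. For $N=n$ the sum is equal to $(P/n)(\Delta^2\log n-(2\Delta-1)\log c_g)$, and $\log c_g\leq M/2$.

Insert these bounds in \eqref{had} and divide by $\Delta$. We have $\Delta/n\leq\frac{22}{21}\rho$ and
$$\frac{\delta\log N'-\log c_g}\Delta-\log\Delta\geq\Lambda-\log\frac an-\frac{\log n}\Delta-\frac Mn\geq\Lambda-0.75.$$
The result is
\begin{equation}\label{G}
G(\rho):=\big[(P-1)(0.9-1.05\rho)-0.2\big]\log P-0.76P\rho+\Lambda-0.75\leq\sum_{p<P}\kappa_p.
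\end{equation}

If $\rho\leq1/10$, then \eqref{G} and \eqref{Lam} give
$$[0.295(P-1)-0.2]\log P\leq0.41P+1.42,$$
which is false for $P\geq11$. If $1/10\leq\rho\leq1/2$, then \eqref{G} gives
$$\rho G(\rho)\leq\sum_{p<P}\lambda_p\leq1.5+0.11(P-11).$$
But $\rho G(\rho)$ is concave in $\rho$. At $\rho=1/10$ it is at least $1.9+0.18(P-11)$, and at $\rho=1/2$ it is at least $2.1+0.25(P-11)$. This is a contradiction.

\subsection{} {\bf Proof of Theorem \ref{A} for $b=1$ and $P\leq7$.}

The integers $n$ such that $n(n+1)$ has no prime factor above $7$ are listed in \cite{L}. Omitting $1$ and the prime powers, they are
$$6,\ 14,\ 15,\ 20,\ 24,\ 35,\ 48,\ 63,\ 80,\ 224,\ 2400,\ 4374.$$
By \ref{setup}, $c_g>1$ is a product of some of the prime powers exactly dividing $n$, and $\delta\geq(n\log c_g)/M$. By Corollary \ref{pieces}, for $p\mid an$ we have $\delta\equiv\pm1\pmod p$ if $p\mid c_g$, and $\delta\equiv0,-2\pmod p$ otherwise.

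For $n=6,24,48,80$ we get $\delta\geq2,7,12,26$ respectively, contradicting $\delta\leq a/p-2$. Six more cases follow from the congruences.
\begin{itemize}
\item $n=14$. Here $c_g=2$ and $\delta\leq6$. The prime $7$ forces $\delta=5$, which fails modulo $3$.
\item $n=15$. Here $c_g=3$ and $5\leq\delta\leq7$. The prime $2$ forces $\delta=6$, which fails modulo $5$.
\item $n=20$. Here $\delta\in\{8,9\}$, and both fail modulo $7$.
\item $n=35$. Here $14\leq\delta\leq17$. The primes $2,3$ force $\delta=16$, which fails modulo $7$.
\item $n=63$. Here $\delta\in\{26,28,30\}$. Modulo $7$ we need $\delta\neq30$ and $7\nmid c_g$. But $c_g=9$ gives $\delta\geq29$.
\item $n=2400$. Here $312\leq\delta\leq341$, so $c_g=3$. At $7$ the pieces contain $5,42,294,2058$ roots of $F$, so $\delta\in\{336,341\}$. Both fail modulo $5$.
\end{itemize}

For the last two cases we use \eqref{Psi}, noting that $\Psi$ is concave. If $n=224$, then $72\leq\delta\leq111$, so $\Psi(\delta)>320>225(\lambda_2+\lambda_3+\lambda_5)$. If $n=4374$, then $335\leq\delta\leq2186$, so $\Psi(\delta)>3400>4375(\lambda_3+\lambda_5)$. Both contradict Lemma \ref{loss} ii).

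\section{A bound for resultants}

\subsection{}\label{nehari} We need a case of Nehari's inequality for nonoverlapping domains \cite{N}, and we include the argument.

\begin{lem*}
Let $\Phi\in\C[y]$ have degree $n$, leading coefficient $A$, and no critical values other than $0$ and $1$. Divide the zeros of $\Phi-1$, counted with multiplicity, into two families $S,T$ with no common point. Then
$$\prod_{y\in S}\prod_{y'\in T}|y-y'|\geq(4/|A|)^{|S||T|/n}.$$
\end{lem*}
\begin{proof}
Let $w_i$ be the distinct zeros, with multiplicities $\nu_i$. The domain $\Omega=\C\setminus(-\infty,0]$ has conformal radius $4$ at $1$, and $\Phi$ is unramified over $\Omega\setminus\{1\}$. So $\Phi^{-1}(\Omega)$ is a disjoint union of simply connected domains $D_i\ni w_i$, on which $\Phi$ is conformally equivalent to $z\mapsto z^{\nu_i}$. The conformal radius $r_i$ of $D_i$ at $w_i$ therefore satisfies
\begin{equation}\label{rad}
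r_i^{\nu_i}|A|\prod_{j\neq i}|w_i-w_j|^{\nu_j}=4.
\end{equation}

For $0<t<1$ let $\omega_i$ be the image, under the Riemann map of $(D_i,w_i)$, of the uniform probability measure on $|z|=t$. By the mean value property, $\iint\log|y-y'|\,d\omega_i\,d\omega_j$ equals $\log|w_i-w_j|$ if $i\neq j$, and $\log(tr_i)$ if $i=j$. The logarithmic energy of a real measure of total mass zero is nonnegative. Letting $t\to1$ we find that, if $\sum\chi_i=0$, then
$$\sum_i\chi_i^2\log r_i+\sum_{i\neq j}\chi_i\chi_j\log|w_i-w_j|\leq0.$$
Take $\chi_i=\nu_i\epsilon_i$, where $\epsilon_i=|T|/n$ on $S$ and $\epsilon_i=-|S|/n$ on $T$. By \eqref{rad} this becomes
$$\sum_i\nu_i\epsilon_i^2\log\frac4{|A|}\leq\sum_{i<j}\nu_i\nu_j(\epsilon_i-\epsilon_j)^2\log|w_i-w_j|,$$
which is the assertion.
\end{proof}

\subsection{}\label{cover} Here $b$ and $c$ may be in either order. Suppose $F=gh$ and $\rho=\delta/a\leq1/2$. For $p\mid b$ let $\rho_pc$ be the number of large roots of $g$. Put
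$$\cL=\frac1a\sum_{p\mid abc}\ell_p\log p,\qquad\varepsilon=\frac2a\log\frac{abc}2,$$
$$C(m)=\log m+\sum_{p\mid m}\frac{\log p}{p-1}-\Big(1-\frac1{2m}\Big)\log4.$$

\begin{prop*}
Let $c=km$. Then, summing over those $p^e\|b$ for which $\gcd(e,c)$ divides $m$,
$$\frac{kb}a\sum\big[(\rho_p-\rho)^2+\rho_p(1-\rho_p)\big]\,e\log p\ \leq\ \rho\,C(m)+\cL+\varepsilon.$$
\end{prop*}
\begin{proof}
Let $\Phi(y)=y^{mb}((a-by^m)/c)^c$. It has degree $am$ and leading coefficient $\pm(b/c)^c$. Its critical points satisfy $y^m\in\{0,a/b,1\}$, so its critical values lie in $\{0,1\}$. If $g(x)=0$ and $y=x^k$, then $\Phi(y)=1$ and $y\Phi'(y)=-mabs$. These $y$ form a set $S$ of $\delta$ simple zeros of $\Phi-1$. Let $T$ consist of the remaining zeros, and let $E=\prod_{S\times T}(y-y')\in\Q^*$. For each prime $p$ put
$$Q_p=v(E)+\delta(1-\rho/m)\,c\,v(b/c).$$
Lemma \ref{nehari} says that
\begin{equation}\label{glob}
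\sum_pQ_p\log p\geq\delta(1-\rho/m)\log4.
\end{equation}
Let $W$ be the value of $W_k$ on the set of all roots of $g$. Expressing $E$ through $\Phi'$ gives
$$Q_p=\delta v(mab)+\sum_{g(x)=0}\big(v(s)-kv(x)\big)-k\rho\delta\,v(b/c)-W.$$
We bound this from above, writing $B_p=2v(g(1))+\ell_p$.

Suppose $p\nmid abc$. Then $s$ is a unit, for otherwise $x\equiv1$ and $p\mid F(1)$. So $Q_p\leq0$.

Suppose $p^e\|a$. Then $W\geq W_1(U)$, so $Q_p\leq B_p$ by Lemma \ref{loss} i).

Suppose $p^e\|b$. Put $j=\rho_pc=\delta-|U|$. Let $\Sigma$ count the ordered pairs of large roots of $g$, equal or not, whose labels have the same $k$th power. As $p\nmid m$, Lemma \ref{large} i) gives $v(y/y'-1)\geq eb/c$ for such pairs. Hence
$$W\geq W_1(U)-\frac em(\delta^2-|U|^2-j)+\frac{eb}c(\Sigma-j).$$
A large root has $v(s)=-ea/c$ and $kv(x)=-e/m$. Substituting, and using Lemma \ref{loss} i), we get
\begin{align*}
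Q_p&\leq B_p-e\Big[\frac{|U|^2}m-\frac{b\delta^2}{am}+\frac bc\Sigma\Big]\\
&=B_p-e\Big[ka(\rho_p-\rho)^2+\frac bc\Big(\Sigma-\frac{j^2}m\Big)\Big].
\end{align*}
We always have $\Sigma\geq j^2/m$. If $\gcd(e,c)$ divides $m$, then $\Sigma=kj$ by Lemma \ref{large} ii), and the last term in the bracket is $kb\rho_p(1-\rho_p)$.

Suppose $p^e\|c$, and let $j=\delta-|U|$ be the number of small roots of $g$. For these $s$ is a unit, and $W\geq j(j-1)ke/b+W_k(U)$. By Lemma \ref{powers} i), ii),
$$Q_p\leq B_p+\delta v(m)+\theta+ke\Big[\frac{\delta^2}a-\frac{j^2}b-\frac{|U|^2}c\Big],$$
where $\theta=\delta/(p-1)$ if $p\mid m$ and $\theta=0$ otherwise. The bracket is at most $0$ by Cauchy--Schwarz.

Insert these bounds in \eqref{glob}, use $|g(1)|\leq abc/2$, and divide by $a$.
\end{proof}

\section{The general case}

By section 3 and symmetry we may assume that $b>c\geq2$. Suppose that $F=gh$ with $1\leq\delta\leq(a-2)/2$. We keep the notation of \ref{cover}.

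\subsection{}\label{special} The first step is a strong restriction on $c$.

\begin{lem*}
There is a prime $p_0$, with $p_0^e\|c$ and $D=\gcd(e,b)\geq2$, at which $g$ has exactly $jb/D$ small roots for some $0<j<D$. Moreover $c\geq25$.
\end{lem*}
\begin{proof}
Every complex root satisfies $|x|^{-c}\leq(1+2b/c)^{c/b}<3$. Suppose $c_g=1$. By Lemma \ref{large} iii), with $b$ and $c$ interchanged, the product of the numbers $(x^{-c}-1)/c$ over the roots of $g$ is a nonzero integer. Hence $c\leq3$. At a prime dividing $c$ all roots of $g$ are units, so $\delta\leq c-2$. Thus $c=3$ and $1/x$ is an integer with $|1/x|^3<3$. But $|x|\neq1$.

So some prime $p_0$ divides $c_g$. As $\delta<b$, the first assertion follows from Lemma \ref{large} ii), again with $b$ and $c$ interchanged.

Since $p_0^D\mid c$ and $\gcd(D,c)=1$, the only possibilities with $c<25$ are $(c,D)=(9,2)$ and $(8,3)$. In both cases $a$ is prime to $6$. Write $\delta=jb/D+i$, where $i$ is the number of unit roots of $g$ at $p_0$. If $p\mid a$, then $b\equiv-c\pmod p$, so by Corollary \ref{pieces}
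$$p\mid(Di-jc)(Di-jc+2D).$$
For $c=9$ the pieces at $3$ give $i\in\{0,1,6,7\}$, and $i\leq3$ since $2\delta\leq b+7$. Then $p=5$ if $i=0$, and $p=7$ if $i=1$. For $c=8$ we have $i\in\{0,2,4,6\}$ and $j\in\{1,2\}$, which force $p=5$. In each case $a$ is a power of a prime $p\geq5$, so $\delta\leq a/5-2$. This contradicts $\delta\geq b/D$.
\end{proof}

\subsection{}\label{Lbound} Thus $a\geq51$. Put $L=\log a$. We have $\varepsilon\leq(2/a)\log(a^3/8)\leq0.39$, and $\varepsilon\leq0.12$ if $a\geq250$.

\begin{lem*}
$\cL\leq\log(L+1)+0.2$ and $\cL\leq L/16+1.27$.
\end{lem*}
\begin{proof}
By Lemma \ref{loss} ii), $\cL\leq\sum w_p\lambda_p$, where $w_p=N/a$ if $p^2\mid N\in\{a,b,c\}$, and $w_p=0$ otherwise. We have $\sum w_p\log p\leq\frac12(\log a+\frac ba\log b+\frac ca\log c)\leq L$. So for each positive integer $Y$,
$$\cL\leq\frac LY+\sum_p\max\Big(0,\lambda_p-\frac{\log p}Y\Big).$$
Taking $Y=16$ gives the second bound. For the first, note that
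$$\sum_p\Big(\lambda_p-\frac{\log p}p\Big)<0.19,\qquad\sum_{p<Y}\Big(\frac Yp-1\Big)\log p\leq\log(Y-1)!\leq Y\log Y-Y+1.$$
Hence $\cL\leq(L+1)/Y+\log Y-0.81$. Take $Y$ to be the integer nearest to $L+1$.
\end{proof}

\subsection{} We apply Proposition \ref{cover} twice. First interchange $b$ and $c$, take $m=D$, and keep only the term for $p_0$. Since $e\geq D$ and $(j/D)(1-j/D)\geq(D-1)/D^2$, we get
\begin{equation}\label{I}
\frac ba\,\Gamma\leq\frac{C(D)}2+\cL+\varepsilon,\qquad\text{where }\ \Gamma=c\,\frac{D-1}{D^2}\log p_0.
\end{equation}
Next keep the original order and take $m=c$. The bracket in the proposition is $(1-2\rho)\rho_p+\rho^2$, and $\sum\rho_pe\log p=\log b_g\geq\rho\log(b/5)$ by Lemma \ref{large} iii). Hence
\begin{equation}\label{II}
\frac ba\,\rho\,\big[(1-\rho)\log b-(1-2\rho)\log5\big]\leq\rho\,C(c)+\cL+\varepsilon.
\end{equation}
Here $b/(aD)\leq\rho\leq1/2$ and $D\leq\log_2c$. The first inequality will show that $a$ is very large compared with $c$, and the second that it is not. We use the bounds $0<C(m)\leq2\log m-1$ for $m\geq2$, and
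$$C(2)<0.347,\quad C(3)<0.493,\quad C(4)<0.867,\quad C(5)<0.765,\quad C(32)<2.8.$$

\subsection{} {\bf Proof of Theorem \ref{A} for $c\neq32$.}

Suppose that $L>3c$, so that $L>75$. The bracket in \eqref{II} is at least $\frac12\log b$. Dividing by $\rho$ and using Lemma \ref{Lbound}, we get
$$0.49L\leq2\log(L/3)+1.01\log_2(L/3)\,\big(\log(L+1)+0.21\big).$$
This is false for $L\geq75$. Hence $L\leq3c$.

If $a\leq10c$ we have $b/a>1/2$, and if $a>10c$ we have $b/a>0.9$. So \eqref{I} and Lemma \ref{Lbound} imply one of the inequalities
\begin{align}
0.5\,\Gamma&\leq\log(\log(10c)+1)+0.59+C(D)/2,\label{fin1}\\
0.9\,\Gamma&\leq\log(3c+1)+0.32+C(D)/2.\label{fin2}
\end{align}

Suppose $c<128$. Then $D\leq5$. The conditions $p_0^e\|c$, $D\mid e$ and $\gcd(D,c)=1$ give the lower bounds for $p_0$ and $c$ in the table. The last three columns are evaluated at these bounds.
$$\begin{array}{c|c|c|c|c|c}
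D&p_0\geq&c\geq&\Gamma>&\text{right side of \eqref{fin1}}<&\text{right side of \eqref{fin2}}<\\ \hline
2&3&25&6.86&2.64&4.83\\
3&2&40&6.16&2.79&5.37\\
4&3&81&16.6&3.07&6.26\\
5&2&96&10.6&3.04&6.37
\end{array}$$
Both inequalities fail in every row. They continue to fail as $c$ increases, since $\Gamma$ is linear in $c$.

Suppose $c\geq128$. Then $\Gamma\geq c\log2/(\log_2c+2)$ and $C(D)/2\leq\log\log_2c-0.5$. At $c=128$ these give $\Gamma>9.85$, while the right sides are less than $4.14$ and $7.73$. Again both inequalities fail, and the left sides grow faster.

\subsection{} {\bf Proof of Theorem \ref{A} for $c=32$.}

Here $p_0=2$, $D=5$ and $b$ is an odd multiple of $5$. We use $\cL\leq L/16+1.27$.

Suppose $L\geq25$, so that $b/a>1-10^{-9}$. The left side of \eqref{II} minus $\rho C(32)$ is concave in $\rho$. Evaluating it at $\rho=b/(5a)$ and $\rho=1/2$, we get $0.16L-0.76\leq L/16+1.28$, which is false. So $L<25$.

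Now \eqref{I} gives $3.548\,b/a\leq0.383+\cL+\varepsilon$. If $a>1000$, the left side exceeds $3.4$ and the right side is less than $3.3$. If $97\leq a\leq1000$, the left side exceeds $2.37$ and the right side is less than $2.34$. There remain $b=35,45,55$. For these only $2$ and $3$ can divide $abc$ twice, so $\cL\leq\lambda_2+\lambda_3<0.88$. The left side exceeds $1.8$ and the right side is less than $1.7$.

This completes the proof of Theorem \ref{A}.

\section{Finite dimensional modules}

\subsection{}\label{disjoint} The formula for $|X_{m,n}|$ follows from \ref{notation}. Disjointness is where irreducibility is used.

\begin{prop*}
If $x$ is a root of $F_{b,c}$ and $j\geq1$, then $x^j$ has degree $a-2$ over $\Q$ and norm $\pm(c/b)^j$. The sets $X_{m,n}$ are pairwise disjoint.
\end{prop*}
\begin{proof}
For the first claim we may assume that $b>c$. By Theorem \ref{A} it is enough to show that roots $x,x'$ whose ratio $\zeta$ is a root of unity are equal. The Galois group is transitive, so we may assume that $x$ is large at a prime $p\mid b$. Then $x'$ is large too, and $v(\zeta^c-1)>1$ by Lemma \ref{large} i). Hence $\zeta^c=1$, so $x^c=x'^c$ and $x=x'$.

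Now suppose $F_{b,c}(\eta^t)=0=F_{b',c'}(\eta^{t'})$. Comparing degrees and norms of $\eta^{tt'}$ gives $b+c=b'+c'$, $b^{t'}=b'^{\,t}$ and $c^{t'}=c'^{\,t}$. If $t<t'$, then $b'\geq b$ and $c'\geq c$, with one inequality strict, which is impossible. By symmetry $t=t'$, and then $(b,c)=(b',c')$.
\end{proof}

\subsection{}\label{weights} Assume $\eta\neq1$. We use the usual description of weight modules over a generalized Weyl algebra, as in \cite{DGO}. The elements $ud$ and $du$ generate a polynomial ring $R$ in two variables. It has an automorphism $\sigma$ such that $dr=\sigma(r)d$, $ru=u\sigma(r)$ and $\sigma(ud)=du$; see \cite[\S1]{CM}. The elements $x_i=\sigma^i(ud)$ satisfy $x_{i+2}=(1+\eta)x_{i+1}-\eta x_i+1$. Hence
\begin{equation}\label{xi}
x_i=w_1+\frac i{1-\eta}+\eta^iw_2,\qquad\text{where }R=K[w_1,w_2].
\end{equation}
In particular $\sigma$ acts freely on the maximal ideals of $R$.

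A finite dimensional module is a direct sum of submodules, each supported on one orbit. Let $M$ be supported on the orbit of $\fm$, and let $M_i$ be the generalized weight space of $\sigma^{-i}(\fm)$. Make $r\in R$ act on $M_i$ as $\sigma^{-i}(r)$. Then $\fm$ acts nilpotently, and $u:M_{i-1}\to M_i$ and $d:M_i\to M_{i-1}$ are $R$-linear maps with both composites equal to $x_i$. Conversely, any such data define an $A_\eta$-module.

Let $Z=\{i\in\Z\mid x_i\in\fm\}$. If $i\notin Z$, then $u:M_{i-1}\to M_i$ is an isomorphism and determines $d$. So $M=0$ if $|Z|\leq1$. We read off three facts from \eqref{xi}.
\begin{itemize}
\item If $i\neq j$ lie in $Z$, then $\eta^{j-i}\neq1$ and $\fm=(x_i,x_j)$.
\item If $\eta^n\neq1$, there is exactly one $\fm$ with $0,n\in Z$.
\item If $1\leq m<n$, there is an $\fm$ with $0,m,n\in Z$ if and only if $\eta\in X_{m,n}$.
\end{itemize}
Replacing $\fm$ by another point of its orbit translates $Z$. By Proposition \ref{disjoint}, $|Z|\leq3$ always, and at most one orbit has $|Z|=3$.

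\subsection{} {\bf Proof of Theorem \ref{B}.}

Suppose $Z=\{0,n\}$. Then $M_i=0$ unless $0\leq i<n$, and the remaining $M_i$ are identified by $u$ with one $R$-module $V$. The only condition is that $x_0$ and $x_n$ annihilate $V$. So $V$ is a vector space over $R/\fm=K$, and $M$ is a sum of copies of a simple module of dimension $n$.

Suppose $Z=\{0,m,n\}$. Then $M$ amounts to two $R$-modules $V_1=M_{m-1}$ and $V_2=M_m$, with $x_0V_1=0=x_nV_2$, and $R$-linear maps $u:V_1\to V_2$, $d:V_2\to V_1$ whose composites are $x_m$. Since $R/(x_0)$ and $R/(x_n)$ are generated by $x_m$, the action of $R$ is determined by $u$ and $d$. Both maps are annihilated by $(x_0,x_n)=\fm$, so $udu=0=dud$. Conversely, two linear maps with $udu=0=dud$ define such a module.

These modules are thus the representations of the oriented cycle on two vertices in which all paths of length three vanish. That is a Nakayama algebra, with one indecomposable module of each length $1,2,3$ and each top. The two simple modules correspond to $A_\eta$-modules of dimensions $m$ and $n-m$.

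Finally, each $j$ with $\eta^j\neq1$ occurs as a difference of two elements of $Z$ in exactly one way, up to translation. It is the dimension of a simple module precisely when those elements are consecutive. If $\eta\in X_{m,n}$, then $\eta$ is not a root of unity by \ref{notation}, and $j=n$ is the only exception. This proves the theorem.

\begin{cor*}
There are only finitely many $\eta$ of any given degree over $\Q$ for which Weyl's theorem fails. The rational ones are $-2$ and $-1/2$.
\end{cor*}
\begin{proof}
If $F_{b,c}(\eta^t)=0$, then $b+c\leq[\Q(\eta):\Q]+2$ by Theorem \ref{A}. So $\eta^t$ lies in a finite set, the height of $\eta$ is bounded, and Northcott's theorem applies. In degree one, $\eta^t$ is $-2$ or $-1/2$, and so $t=1$.
\end{proof}

\section{Concluding remarks}

\subsection{} If $x_0\in\fm$, the Verma module with highest weight $\fm$ has length equal to the number of nonnegative elements of $Z$. So by \ref{weights} every Verma module has length at most $3$, and at most one has length $3$. The first of these statements is in \cite[5.5]{CM}. The proof there replaces $\eta$ by $|\eta|$ in the defining equations of $X_{m,n}$, a step we have not been able to justify. That statement can also be read as a fact about tangent lines to monomial space curves, for which see \cite{BP}.

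\subsection{} We have not determined the Galois group of $F_{b,c}$. Nor have we shown that $F_{b,c}(x^t)$ is irreducible for $t>1$. The latter would mean that every nonempty $X_{m,n}$ is a single Galois orbit, which Theorem \ref{A} gives when $m$ and $n$ are coprime.

\end{document}
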